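\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}

\title{Weyl's law for critical and supercritical Gaussian multiplicative chaos\\ and the freezing transition of random Dirac operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
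\maketitle

\begin{abstract}
We determine the low-energy spectrum of the planar Dirac operator in a short-range Gaussian vector potential, for every strength of disorder. The integrated density of states follows a power law whose exponent freezes at the critical point of Gaussian multiplicative chaos (GMC). This proves predictions made in the physics literature in 1994 and 2002, and we also find the logarithmic corrections. When the underlying field is $\star$-scale invariant, we obtain exact asymptotics and a scaling limit for eigenvalues and eigenstates. The limit is a Cauchy transform between two chaos measures. As applications we obtain: (i) a Weyl law valid for subcritical, critical and supercritical chaos; (ii) a transition from diffuse to purely atomic eigenstates; and (iii) dynamical delocalisation at zero energy, with a polynomial lower bound on transport.
\end{abstract}

\section{Introduction}

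\subsection{Setup and main results}

The planar Gaussian multiplicative chaos (GMC) $e^{\gamma X(x)}\dd x$ of a log-correlated field $X$ has three phases. It is a diffuse multifractal measure for $\gamma<2$ \cite{Kah85}, is barely free of atoms at $\gamma=2$ \cite{DRSV14a,DRSV14b}, and freezes into a purely atomic measure for $\gamma>2$ \cite{MRV16,BH25}. The Weyl laws known to us all concern the first phase. Berestycki and Wong \cite{BW23} proved one for the Laplacian of subcritical Liouville quantum gravity (LQG). Wong \cite{Won26} raised the question of a Weyl law at $\gamma=2$, and deduced from a limit theorem for power variations of critical chaos that the Laplacian then has essential spectrum.

In this article we prove a Weyl law that holds in all three phases. It concerns the operator for which the freezing of the planar free field was predicted \cite{CMW96}, namely the Dirac operator in a random vector potential:
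\[
H:=\sigma_1(-i\partial_1-A_1)+\sigma_2(-i\partial_2-A_2)\qquad\text{on }L^2(\R^2;\mathbb C^2).
\]
Here $\sigma_1,\sigma_2$ are Pauli matrices, and $A_1,A_2$ are independent centred stationary Gaussian fields with the same covariance $\kappa$. We assume that $\kappa\in C_c^\infty(\R^2)$ is radial with positive integral, and measure the disorder by the number $\gamma>0$ for which
\[
\int_{\R^2}\kappa(x)\,\dd x=\frac{\pi\gamma^2}{2}.
\]
Write $Q:=(0,1)^2$ and $Q_\ell:=\ell Q$. The density of states $\cN$ and its integrated version $N$ are defined by
\[
\int F\,\dd\cN:=\E\Tr\big[\ind_QF(H)\ind_Q\big]\quad(F\ge0),\qquad N(E):=\tfrac12\,\cN([-E,E]).
\]

Our results involve the exponents
\begin{equation}\label{eq:exponents}
(z,\theta):=\begin{cases}(1+\gamma^2/2,\ 0)&\gamma<2,\\ (3,\ 1/2)&\gamma=2,\\ (2\gamma-1,\ 3\gamma/4)&\gamma>2,\end{cases}
\end{equation}
and the two mutually asymptotically inverse functions
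\[
\tau(r):=r^z(1+\log r)^{-\theta}\quad(r\ge1),\qquad L(T):=T^{1/z}\big(z^{-1}\log T\big)^{\theta/z}\quad(T>1).
\]
We also set
\[
\rho(x):=\frac{4}{\gamma^2}\int_{|x|}^\infty r\kappa(r)\,\dd r,
\]
which is smooth, radial and compactly supported, with $\rho(0)=1$. Some of our statements use the assumption
\begin{equation}\label{eq:star}
\rho\text{ is non-negative and positive definite.}\tag{$\star$}
\end{equation}
This says that $\rho$ is the seed of a $\star$-scale invariant field, as in \cite{Won26}. Every such seed occurs, for every $\gamma$: take $\kappa(r)=-\gamma^2\rho'(r)/(4r)$.

\begin{theo}\label{thm:dos}
Let $\gamma>0$.
\begin{itemize}
\item[(i)] As $E\to0^+$ we have $N(E)\asymp L(1/E)^{-2}$. That is,
\[
N(E)\asymp\begin{cases}E^{4/(2+\gamma^2)}&\gamma<2,\\ E^{2/3}\,(\log\frac1E)^{-1/3}&\gamma=2,\\ E^{2/(2\gamma-1)}\,(\log\frac1E)^{-3\gamma/(4\gamma-2)}&\gamma>2.\end{cases}
\]
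\item[(ii)] Under \eqref{eq:star}, the product $N(E)L(1/E)^2$ converges to a constant $\mathfrak c=\mathfrak c(\kappa)\in(0,\infty)$.
\end{itemize}
\end{theo}

Our second result describes the individual eigenvalues and eigenstates. A gauge transformation (Lemma \ref{lem:gauge}) turns $A$ into $\frac\gamma2(-\partial_2h,\partial_1h)$, where $h$ is a smooth Gaussian field that is log-correlated at large distances. We work in this gauge and identify $\R^2$ with $\mathbb C$. For a bounded open set $D$, let
\begin{equation}\label{eq:K}
K_Dg(x):=\frac{i}{2\pi}\int_D\frac{e^{\gamma(h(y)-h(x))/2}}{x-y}\,g(y)\,\dd y,\qquad
R_D:=\begin{pmatrix}0&K_D\\K_D^*&0\end{pmatrix},\qquad H_D:=R_D^{-1},
\end{equation}
where $K_D$ acts on $L^2(D)$. We check in Section \ref{sec:ops} that $H_D$ is a self-adjoint realisation of $H$ on $D$ with discrete spectrum.

Under \eqref{eq:star}, let $X$ be the $\star$-scale invariant field with seed $\rho$, and let $G$ be an independent copy of $h$. Let $M^\pm$ be the chaos measures of $\pm X$ with parameter $\gamma$ (see Section \ref{sec:gmc}), and put $\mu^\pm:=e^{\pm\gamma G}M^\pm$. The limiting operator is the Cauchy transform
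\begin{equation}\label{eq:cK}
\cK_D:L^2(D,\mu^+)\to L^2(D,\mu^-),\qquad \cK_Dg(x):=\frac{i}{2\pi}\int_{D\setminus\{x\}}\frac{g(y)}{x-y}\,\mu^+(\dd y).
\end{equation}
Let $\cR_D$ be the corresponding block operator on $L^2(D,\mu^-)\oplus L^2(D,\mu^+)$.

\begin{theo}\label{thm:limit}
Assume \eqref{eq:star}, let $\gamma>0$, and let $D$ be a bounded open set whose boundary has zero area. Almost surely, $\cK_D$ is compact. Denote by $1/E_n$ the non-zero eigenvalues of $\cR_D$ and by $(f_n^-,f_n^+)$ orthonormal eigenvectors. Denote by $(E_n^\ell,\psi_n^\ell)$ the eigenvalues and orthonormal eigenstates of $H_{\ell D}$. Then
\[
\Xi_\ell:=\sum_n\delta_{\tau(\ell)E_n^\ell}\otimes\ell^2|\psi_n^\ell(\ell x)|^2\dd x
\ \xrightarrow[\ell\to\infty]{(d)}\
\Xi:=\sum_n\delta_{E_n}\otimes\big(|f_n^-|^2\mu^-+|f_n^+|^2\mu^+\big)
\]
for the vague topology on $\R\times\overline D$.
\end{theo}

\subsection{Motivation and applications}

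\subsubsection{Random Dirac fermions}

The operator $H$ is a basic example of a two-dimensional disordered system that is critical along a whole line of parameters; see the review \cite{EM08}. In the physics literature the disorder is usually measured by $g=\gamma^2/2$. Ludwig, Fisher, Shankar and Grinstein \cite{LFSG94} predicted $N(E)\approx E^{2/z}$ with dynamical exponent $z=1+g$. Chamon, Mudry and Wen \cite{CMW96} then observed that the zero-energy state freezes at $g=2$. Horovitz and Le Doussal \cite{HL02} and Motrunich, Damle and Huse \cite{MDH02} argued that the dynamical exponent freezes as well, becoming $z=\sqrt{8g}-1$ for $g>2$; see also \cite{MRF03}. These arguments rely on replica, renormalisation group or strong-randomness methods.

Theorem \ref{thm:dos} confirms both formulae. To our knowledge the exponent had not been established rigorously for any $\gamma>0$. The logarithmic factors come from the corrections to the free energy of a log-correlated field, which were predicted in \cite{CL01} and proved in \cite{DRSV14b,MRV16}. The closest rigorous results that we know of concern other operators. Kotowski and Vir\'ag \cite{KV17} determined the singularity of the density of states for one-dimensional random hopping. Biskup, Ding and Goswami \cite{BDG20} found a freezing transition in the exit time exponent of the random walk driven by the planar free field.

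\subsubsection{Spectral geometry at and beyond criticality}

The operator $\cK_D$ is a close relative of the LQG Laplacian. If $\mu^+$ is replaced by Lebesgue measure, then $\cK_D\cK_D^*$ has kernel $\frac1{2\pi}\log\frac1{|x-y|}+O(1)$ in the bulk, like the Green operator of the surface with area measure $\mu^-$. That Green operator is compact for $\gamma<2$, with eigenvalue asymptotics given in \cite{BW23} (see \cite{Ber25,BK26} for further developments). Compactness fails at $\gamma=2$ \cite{Won26}, because some small squares carry a mass that is only logarithmically small. With both chaos measures present, the discrete spectrum survives.

\begin{theo}\label{thm:weyl}
In the setting of Theorem \ref{thm:limit}, for every $\gamma>0$,
\[
E^{-2/z}\,\#\{n:0<E_n<E\}\xrightarrow[E\to\infty]{}\mathfrak c\,|D|\qquad\text{in }L^1(\PP),
\]
where $|D|$ is the area of $D$ and $\mathfrak c$ is the constant of Theorem \ref{thm:dos}(ii).
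\end{theo}

In particular, critical chaos has Weyl exponent $2/3$.

\subsubsection{Freezing of the eigenstates}

The function $e^{-\gamma h/2}$ is a formal zero mode of $H$ \cite{AC79}, and its density is a regularised chaos. In the continuum limit at $\gamma=2$, its inverse participation ratios are, up to normalisation, power variations of the kind studied in \cite{Won26}. Theorem \ref{thm:limit} shows that the true low-lying eigenstates are carried by the same chaos measures. Since $M^\pm$ have no atoms for $\gamma\le2$ and are purely atomic for $\gamma>2$, it has the following immediate consequence.

\begin{cor}
In the setting of Theorem \ref{thm:limit}, let $I$ be a bounded interval whose endpoints are almost surely not among the $E_n$. The total density $\Xi_\ell(I\times\cdot)$ of the eigenstates with rescaled energy in $I$ converges in law. The limit has no atoms if $\gamma\le2$, and is purely atomic if $\gamma>2$.
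\end{cor}

\subsubsection{Dynamical delocalisation}

Let $\varphi\in C_c^\infty(\R)$ be equal to $1$ near $0$, and let $\|\cdot\|_2$ be the Hilbert--Schmidt norm. The spreading of wave packets with energies near zero is measured by
\[
\mathcal M_q(T):=\sup_{|t|\le T}\E\,\big\||x|^{q/2}e^{-itH}\varphi(H)\ind_Q\big\|_2^2 .
\]
Dynamical localisation near zero energy would make $\mathcal M_q$ bounded for every $q$, once $\varphi$ has small enough support. This never happens, however strong the disorder.

\begin{theo}\label{thm:transport}
For all $\gamma>0$ and $q>0$ there is $c>0$ such that $\mathcal M_q(T)\ge c\,T^{-2}L(T)^q$ for all large $T$. In particular, $\mathcal M_q(T)$ grows at least polynomially when $q>2z$. Assumption \eqref{eq:star} is not needed.
\end{theo}

Dynamical delocalisation in the plane was proved for random Landau Hamiltonians in \cite{GKS07}, using the quantisation of the Hall conductance. Our proof uses the density of states instead.

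\subsubsection{Discussion}

All the results come from one observation. Between two separated squares $B,B'$ of side $r$, the kernel in \eqref{eq:K} has exponentially decaying singular values, the largest being of order
\[
\frac1r\Big(\int_Be^{-\gamma h}\int_{B'}e^{\gamma h}\Big)^{1/2}.
\]
The part of $h$ living on scales larger than $r$ cancels in this product. What remains has size $\tau(r)$ and enough moments. Hence a box of side $L(1/E)$ holds about one eigenvalue in $(0,E)$, and different boxes interact weakly.

The idea that the lowest energy is set by the peaks and troughs of $h$ underlies the heuristics of \cite{HL02,MDH02}. The decomposition into separated squares is the multipole expansion of \cite{GR87}. Its use for singular values is in the spirit of \cite{BS77,RS89}, and we derive Weyl asymptotics from approximate additivity as in \cite{BS77}. The idea of playing slow transport against a finite-volume estimate comes from \cite{GK04}.

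We do not obtain a formula for $\mathfrak c$ or an upper bound on transport, and we prove nothing new about the critical LQG Laplacian itself.

\subsection{Organisation}

\begin{itemize}
\item Section \ref{sec:prelim} contains the gauge reduction, the facts about GMC that we need, and some operator theory.
\item Section \ref{sec:cauchy} proves the estimates on singular values of $K_D$.
\item Section \ref{sec:dos} passes to infinite volume and proves Theorem \ref{thm:dos}(i).
\item Section \ref{sec:limit} proves Theorems \ref{thm:limit}, \ref{thm:dos}(ii) and \ref{thm:weyl}.
\item Section \ref{sec:transport} proves Theorem \ref{thm:transport}.
\end{itemize}
Constants $c,C$ may change from line to line. They may depend on $\kappa$, on the fixed exponents, and on $D$ or $\varphi$ where these appear.

\section{Preliminaries}\label{sec:prelim}

\subsection{The vector potential and $\star$-scale invariance}

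\begin{lem}\label{lem:gauge}
We can write $A=\frac\gamma2(-\partial_2h,\partial_1h)+\nabla\vartheta$ with $h$ and $\vartheta$ smooth. Here $h$ is a centred Gaussian field with $h(0)=0$ and stationary increments, and
\begin{equation}\label{eq:V}
V(x):=\E\big[(h(y+x)-h(y))^2\big]=2\int_0^\infty\big(1-\rho(e^{-u}x)\big)\dd u=2\log(1\vee|x|)+O(1).
\end{equation}
\end{lem}

\begin{proof}
The spectral density of $A$ is $\widehat\kappa(k)$ times the identity matrix, and $\widehat\kappa$ decays rapidly. Project the spectral representation of $A$ onto the directions $k^\perp$ and $k$. This splits $A$ into two smooth stationary Gaussian fields, one divergence-free and one curl-free, and these have potentials $\frac\gamma2h$ and $\vartheta$. We get
\[
V(x)=\frac{8}{\gamma^2}\int_{\R^2}\frac{1-\cos(k\cdot x)}{|k|^2}\,\widehat\kappa(k)\,\frac{\dd k}{4\pi^2},\qquad\text{so that}\qquad\Delta V=\frac{8\kappa}{\gamma^2}.
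\]
The integral in \eqref{eq:V}, with its factor $2$, has Laplacian $-2\rho'(|x|)/|x|=8\kappa/\gamma^2$ as well. Both functions are smooth, radial and zero at the origin, so they agree. The last equality in \eqref{eq:V} holds because $\rho$ has compact support and $1-\rho(x)=O(|x|^2)$.
\end{proof}

Conjugation by $e^{i\vartheta}$ removes $\nabla\vartheta$ from $H$ and changes neither $\cN$ nor $\mathcal M_q$. From now on $\vartheta=0$.

Let $\rho$ be a seed satisfying \eqref{eq:star}, supported in the ball of radius $R_0\ge1$. The $\star$-scale invariant field is the limit of smooth Gaussian fields $(X_t)_{t\ge0}$ with
\[
\E[X_s(x)X_t(y)]=\int_0^{s\wedge t}\rho\big(e^u(x-y)\big)\dd u .
\]
Let $(\cF_t)$ be their filtration. The process $(X_{u+t}-X_u)_{t\ge0}$ is independent of $\cF_u$ and has the law of $(X_t(e^u\cdot))_{t\ge0}$. Its restrictions to sets at mutual distance more than $R_0e^{-u}$ are independent.

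Given a compact set, let $\Omega_u(\eps)$ be the event that $|X_u(x)-X_u(y)|\le\eps u$ whenever $x,y$ lie in that set and $|x-y|\le2R_0e^{-u}$. The Borell--TIS inequality and a union bound give
\[
\PP\big(\Omega_u(\eps)^c\big)\le Ce^{2u-c\eps^2u^2}\xrightarrow[u\to\infty]{}0 .
\]

If the function $\rho$ associated with $\kappa$ satisfies \eqref{eq:star}, then splitting the integral in \eqref{eq:V} at $u=t$ shows that
\begin{equation}\label{eq:selfsim}
h(e^t\,\cdot)\overset{(d)}{=}X_t-X_t(0)+G,
\end{equation}
where $G$ is a copy of $h$ independent of $X$.

\subsection{Gaussian multiplicative chaos}\label{sec:gmc}

Until Lemma \ref{lem:Z}, $X$ is any $\star$-scale invariant field as above. Set
\[
a_t:=e^{(z-1)t}(1+t)^{-\theta}=e^{-t}\tau(e^t),\qquad M_t^\pm(\dd x):=a_t^{-1}e^{\pm\gamma X_t(x)}\dd x,\qquad
p_*:=\begin{cases}4/\gamma^2&\gamma\le2,\\2/\gamma&\gamma>2.\end{cases}
\]
In all three phases we have $z>1$ and $p_*>2/z$. We use the following known results, which apply equally to $-X$.

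\begin{theo}\label{thm:gmc}
\begin{itemize}
\item[(i)] \textup{(\cite{Kah85} for $\gamma<2$; \cite{DRSV14a,DRSV14b} for $\gamma=2$.)} If $\gamma\le2$, then $M_t^+$ converges vaguely in probability to a measure $M^+$ that has no atoms and charges every open set. Moreover, $\sup_t\E[M_t^+(Q)^p]<\infty$ for $0<p<p_*$. We write $M_c^\pm$ for $M^\pm$ when $\gamma=2$.
\item[(ii)] \textup{(\cite{MRV16}.)} If $\gamma>2$ and $\alpha:=2/\gamma$, then $M_t^+$ converges vaguely in law. There is $c_\star\in(0,\infty)$ such that, for every non-negative $f\in C_c(\R^2)$,
\[
\E\big[e^{-M_t^+(f)}\big]\xrightarrow[t\to\infty]{}\E\big[e^{-c_\star M_c^+(f^\alpha)}\big].
\]
\end{itemize}
\end{theo}

For $\gamma>2$ we let $M^+$ and $M^-$ be conditionally independent given $X$, with conditional Laplace functionals $\exp(-c_\star M_c^\pm(f^\alpha))$. They are Poisson sums of atoms. We need two complements to (ii). The first is of a familiar kind, and we include a short derivation from tightness.

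\begin{lem}\label{lem:supermoments}
If $\gamma>2$, then $\sup_t\E[M_t^+(Q)^p]<\infty$ for $0<p<p_*$.
\end{lem}

\begin{proof}
The variables $Y_t:=M_t^+(Q)$ are tight, so there is $y_0$ with $\PP(Y_t>y_0)\le1/4$ for all $t$. Fix $b\in(0,2)$ and a small $\eps>0$.

We first count high squares, as in \cite{Dav06}. The mass of $(0,\frac12)^2$ under $e^{bX_u-b^2u/2}\dd x$ has a positive limit as $u\to\infty$. By Girsanov's theorem, the expected contribution of $\{|X_u-bu|>\eps u\}$ to this mass tends to zero. On $\Omega_u(\eps)$, a square of side $e^{-u}$ that meets $\{|X_u-bu|\le\eps u\}$ satisfies $|X_u-bu|\le2\eps u$ throughout, and so has mass at most $e^{-(2-b^2/2-4\eps)u}$. Hence for large $u$, with probability at least $1/2$, we can select in an $\cF_u$-measurable way
\[
m:=\big\lceil e^{(2-b^2/2-5\eps)u}\big\rceil
\]
squares of side $e^{-u}$ in $Q$, at mutual distance more than $R_0e^{-u}$, on which $X_u\ge(b-2\eps)u$.

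Since $a_t/a_{t+u}\ge e^{-(2\gamma-2)u}$, on this event we have
\[
Y_{t+u}\ge e^{-\gamma(2-b+2\eps)u}\max_{i\le m}Y_t^{(i)},
\]
where the $Y_t^{(i)}$ are, given $\cF_u$, independent copies of $Y_t$. Put $w:=\PP(Y_t>y_0e^{\gamma(2-b+2\eps)u})$. Then $\frac12(1-(1-w)^m)\le\frac14$, so $w\le1/m$. This holds for all $t$ and all large $u$. The tail of $Y_t$ therefore decays, uniformly in $t$, with exponent
\[
\frac{2-b^2/2-5\eps}{\gamma(2-b+2\eps)},
\]
which tends to $2/\gamma$ as $\eps\to0$ and then $b\to2$.
\end{proof}

\begin{lem}\label{lem:joint}
For every $\gamma>0$, the pair $(M_t^+,M_t^-)$ converges vaguely in law to $(M^+,M^-)$. The limit is stationary and has finite range of dependence.
\end{lem}

\begin{proof}
The last sentence is inherited from $X_t$. For $\gamma\le2$ the convergence holds in probability, so let $\gamma>2$.

Fix $u>0$. We have $a_{t-u}/a_t\to e^{-(2\gamma-2)u}$ as $t\to\infty$. Also $M_c^\pm=e^{\pm2X_u-2u}M_c^{\pm,u}$, where $M_c^{\pm,u}$ is the critical chaos of $\pm(X-X_u)$. Applying Theorem \ref{thm:gmc}(ii) to the rescaled field $X-X_u$, we obtain
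\begin{equation}\label{eq:cond}
\E\big[e^{-M_t^\pm(g)}\mid\cF_u\big]\xrightarrow[t\to\infty]{}\E\big[e^{-c_\star M_c^\pm(g^\alpha)}\mid\cF_u\big]
\end{equation}
for every $\cF_u$-measurable non-negative $g\in C_c(\R^2)$.

Let $f_\pm\in C_c(\R^2)$ be non-negative and supported in a square $B$. Put $g_\pm:=f_\pm\,\chi(\pm X_u/u)$, where $\chi:\R\to[0,1]$ is continuous, vanishes on $(-\infty,\frac14]$ and equals $1$ on $[\frac12,\infty)$. On $\Omega_u(\frac14)$ the supports of $g_+$ and $g_-$ are more than $R_0e^{-u}$ apart. Given $\cF_u$, the variables $M_t^+(g_+)$ and $M_t^-(g_-)$ are then independent, and so are $M_c^+(g_+^\alpha)$ and $M_c^-(g_-^\alpha)$. By \eqref{eq:cond},
\begin{equation}\label{eq:jointg}
\E\Big[\ind_{\Omega_u(1/4)}e^{-M_t^+(g_+)-M_t^-(g_-)}\Big]\xrightarrow[t\to\infty]{}\E\Big[\ind_{\Omega_u(1/4)}e^{-c_\star M_c^+(g_+^\alpha)-c_\star M_c^-(g_-^\alpha)}\Big].
\end{equation}

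The function $f_\pm-g_\pm$ is supported in $B\cap\{\pm X_u\le u/2\}$. The $M_c^\pm$-mass of this set is at most $e^{-u}M_c^{\pm,u}(B)$. Cutting $B$ into squares of side $e^{-u}$ gives
\[
\E\big[(e^{-u}M_c^{\pm,u}(B))^{3/4}\big]\le Ce^{-3u/4}\,e^{2u}\,e^{-3u/2}\xrightarrow[u\to\infty]{}0 .
\]
Together with \eqref{eq:cond} for $g=f_\pm-g_\pm$, this shows that we can replace $g_\pm$ by $f_\pm$ on both sides of \eqref{eq:jointg}, and drop the indicator. The error vanishes as $t\to\infty$ and then $u\to\infty$.
\end{proof}

We now return to the field $h$, without assuming \eqref{eq:star}. For a square $B$ of side $r\ge1$, let $h_B$ be the average of $h$ over $B$, and set
\[
Z_B^\pm:=\frac{1}{r\tau(r)}\int_Be^{\pm\gamma(h-h_B)}\dd x .
\]

\begin{lem}\label{lem:Z}
For $0<p<p_*$ we have $\sup_B\E[(Z_B^\pm)^p]<\infty$. The family $(1/Z_B^\pm)_B$ is tight.
\end{lem}

\begin{proof}
By \eqref{eq:V}, the covariance of $h-h_B$ on $B$ is $\log\frac{r}{1\vee|x-y|}+O(1)$. After rescaling $B$ to $Q$, it differs by a bounded amount from the covariance of $X_t$, where $t=\log r$ and $X$ is any fixed $\star$-scale invariant field. Recall that $\tau(r)=ra_t$. Kahane's convexity inequality \cite{Kah85} thus compares $Z_B^\pm$ with $M_t^+(Q)$, up to a lognormal factor with bounded variance. Apply it to $x\mapsto x^p$ and use Theorem \ref{thm:gmc}(i) or Lemma \ref{lem:supermoments} to get the moment bound. Apply it to $x\mapsto e^{-\lambda x}$ and use $M^+(Q)>0$ to get tightness.
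\end{proof}

\subsection{Singular values and Dirac operators}\label{sec:ops}

For a compact operator $K$, let $n(s;K)$ be the number of singular values of $K$ that exceed $s$. We use the following standard facts.
\begin{itemize}
\item Ky Fan's inequality: $n(\sum_ks_k;\sum_kK_k)\le\sum_kn(s_k;K_k)$ for norm-convergent sums.
\item Multiplying $K$ on either side by a contraction does not increase $n(s;K)$.
\item If $K_k=\ind_{B_k}K_k\ind_{B_k'}$, where the $B_k$ are pairwise disjoint and so are the $B_k'$, then $n(s;\sum K_k)=\sum n(s;K_k)$. We call such a sum \emph{orthogonal}.
\end{itemize}
We also need the inequality
\begin{equation}\label{eq:split}
\|\Psi\|_2^2\le n(s;K)\,\|\Psi\|^2+s^2\|\Psi'\|_2^2\qquad\text{whenever }\Psi=K\Psi'.
\end{equation}
To see it, let $\Pi$ project onto the left singular vectors of $K$ with singular value above $s$. Then $\|\Pi\Psi\|_2^2\le n(s;K)\|\Psi\|^2$ and $\|(1-\Pi)K\|\le s$.

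In our gauge,
\[
H=\begin{pmatrix}0&\mathcal D^*\\ \mathcal D&0\end{pmatrix},\qquad
\mathcal D=-2i\,e^{-\gamma h/2}\,\bar\partial\,e^{\gamma h/2},\qquad
\mathcal D^*=-2i\,e^{\gamma h/2}\,\partial\,e^{-\gamma h/2}.
\]
The function $1/(\pi x)$ is the fundamental solution of $\bar\partial$. Therefore $HR_D\psi=\psi$ in $D$ for $\psi\in L^2(D;\mathbb C^2)$, and
\begin{equation}\label{eq:leftinverse}
R_DH\psi=\psi\qquad\text{for $\psi\in H^1$ with compact support in $D$.}
\end{equation}
Thus $R_D$ is compact, self-adjoint and injective, and $H_D=R_D^{-1}$ is a self-adjoint extension of $H|_{C_c^\infty(D)}$. Its spectrum is symmetric, and it has exactly $n(1/E;K_D)$ eigenvalues in $(0,E)$.

By \cite{Che73}, $H$ is essentially self-adjoint on $C_c^\infty(\R^2;\mathbb C^2)$. The group $e^{itH}$ preserves this space and enlarges supports at speed at most one. So $e^{itH}\psi=e^{itH_D}\psi$ for $\psi\in C_c^\infty(D)$, as long as $|t|$ is less than the distance from the support of $\psi$ to $\partial D$. It follows that if $F(E)=\int_{-w}^w\widehat F(t)e^{itE}\dd t$ with $\widehat F$ integrable, then
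\begin{equation}\label{eq:finitespeed}
F(H_D)\ind_B=F(H)\ind_B\qquad\text{for $B\subset D$ whose points are at distance more than $w$ from $\partial D$.}
\end{equation}
Finally, stationarity gives $\E\|F(H)\ind_B\|_2^2=|B|\int|F|^2\dd\cN$ for every Borel set $B$.

\section{Analysis of the Cauchy operator}\label{sec:cauchy}

Fix exponents
\[
p_-\in(1/z,\,2/z),\qquad p_+\in\big(2/z,\,\min(p_*,2)\big).
\]
We will use that for every $\eta>0$,
\begin{equation}\label{eq:potter}
c_\eta(r'/r)^{z-\eta}\le\tau(r')/\tau(r)\le(r'/r)^z\qquad(1\le r\le r').
\end{equation}

Let $\ell\ge1$ and $\Lambda=Q_{2^m\ell}$. We use the dyadic sub-squares of $\Lambda$ of all sides $r\ge r_0$, where $r_0$ is the element of $\ell\,2^{\Z}$ in $[1,2)$. Those of side $\ell$ are called \emph{blocks}. Two squares of the same side are \emph{neighbours} if their closures meet. A pair $(B,B')$ is \emph{admissible} if $B$ and $B'$ are not neighbours but their parents are. In that case $B'=B+rv$ with $v\in\{-3,\dots,3\}^2$.

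The products $B\times B'$ over admissible pairs, together with the products over neighbours of side $r_0$, partition $\Lambda\times\Lambda$ up to a null set. We write $K_{BB'}:=\ind_BK_\Lambda\ind_{B'}$. For a family $\cP$ of pairs we write $K[\cP]:=\sum_{(B,B')\in\cP}K_{BB'}$.

\subsection{Estimate for separated squares}

For dyadic squares $B,B'$ of side $r\ge1$ at distance $d\ge r$, put
\begin{equation}\label{eq:W}
W(B,B'):=\frac1d\Big(\int_Be^{-\gamma h}\int_{B'}e^{\gamma h}\Big)^{1/2}
=\frac{r\tau(r)}{d}\,e^{\gamma(h_{B'}-h_B)/2}\big(Z_B^-Z_{B'}^+\big)^{1/2}.
\end{equation}

\begin{lem}\label{lem:pair}
Write $W=W(B,B')$.
\begin{itemize}
\item[(i)] For all $p,s>0$ we have $n(s;K_{BB'})\le C_p(W/s)^p$. The operator whose kernel is the modulus of that of $K_{BB'}$ has norm at most $W$.
\item[(ii)] If $(B,B')$ is admissible and $0<p<p_*$, then $\E[W^p]\le C\tau(r)^p$.
\item[(iii)] There is $p_0\in(0,1]$ such that $\E[W^{p_0}]\le C\tau(r)^{p_0}(r/d)^{p_0/2}$ for all $d\ge r$.
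\end{itemize}
\end{lem}

\begin{proof}
Let $x_0$ be the centre of $B$. For $x\in B$ and $y\in B'$ we have $|x-x_0|\le|y-x_0|/2$ and $|y-x_0|\ge d$, and
\[
\frac1{x-y}=-\sum_{j\ge0}\frac{(x-x_0)^j}{(y-x_0)^{j+1}} .
\]
The $j$-th term contributes to $K_{BB'}$ an operator of rank one and norm at most $2^{-j}W/(2\pi)$. So the $(j+1)$-th singular value of $K_{BB'}$ is at most $2^{-j}W$, which gives the first part of (i). The second part follows by computing the Hilbert--Schmidt norm.

By \eqref{eq:V}, $h_{B'}-h_B$ is a centred Gaussian variable with variance $2\log(d/r)+O(1)$. Part (ii) follows from \eqref{eq:W}, H\"older's inequality and Lemma \ref{lem:Z}. If $2p<p_*$, the Cauchy--Schwarz inequality gives
\[
\E[W^p]\le C\tau(r)^p(r/d)^{p-\gamma^2p^2/2},
\]
and (iii) follows by taking $p$ small.
\end{proof}

\begin{lem}\label{lem:onescale}
If $\cP$ is a family of admissible pairs of side $r$ and $0<p<p_*$, then
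\[
\E\,n(s;K[\cP])\le C|\cP|\,(\tau(r)/s)^p .
\]
If $\cP$ is a family of pairs of neighbours of side $r_0$, then $\E\,n(s;K[\cP])\le C|\cP|s^{-4}$.
\end{lem}

\begin{proof}
Sorting the pairs by their displacement writes $K[\cP]$ as a sum of at most $49$ orthogonal sums. The first bound then follows from Ky Fan's inequality and Lemma \ref{lem:pair}.

On a bounded set, the operator with kernel $1/(x-y)$ has finite Schatten $4$-norm, since its product with its adjoint has a logarithmic kernel. For neighbours of side $r_0$, the Schatten $4$-norm of $K_{BB'}$ is therefore at most $C\exp(C\operatorname{osc}_{B\cup B'}h)$. This variable has a bounded fourth moment, and the second bound follows.
\end{proof}

\subsection{Upper bound and approximate additivity}

For $k\ge0$, let $K^{(k)}$ be the part of $K_{Q_\ell}$ that comes from admissible pairs of side at most $2^{-k}\ell$ and from neighbours of side $r_0$. Thus $K^{(0)}=K_{Q_\ell}$. Let
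\[
O_\Lambda:=K_\Lambda-\sum_{\text{blocks }B}K_{BB}
\]
be the interaction between different blocks.

\begin{prop}\label{prop:upper}
Uniformly in $\ell\ge1$, $m\ge0$, $k\ge0$ and $s>0$,
\begin{align}
\E\,n(s;K^{(k)})&\le C\Big[2^{-ck}\big(\tau(\ell)/s\big)^{p_+}+\ell^2s^{-4}\Big],\label{eq:whole}\\
\E\,n(s;O_\Lambda)&\le C\,\frac{|\Lambda|}{\ell^2}\Big[\big(\tau(\ell)/s\big)^{p_-}+\ell s^{-4}\Big].\label{eq:offdiag}
\end{align}
\end{prop}

\begin{proof}
Let $\eta>0$ be small. In Ky Fan's inequality we give the threshold $s/2$ to the neighbours of side $r_0$. We give the threshold $c_\eta s2^{-\eta|j|}$ to the admissible pairs of side $2^j\ell$, with $c_\eta$ chosen so that these thresholds sum to at most $s/2$. We then apply Lemma \ref{lem:onescale} and \eqref{eq:potter}.

For \eqref{eq:whole}, there are $O(\ell^2)$ pairs of neighbours, and $O(4^{|j|})$ admissible pairs for each $j\le-k$. The latter contribute at most
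\[
C\big(\tau(\ell)/s\big)^{p_+}\sum_{j\le-k}2^{|j|(2-(z-2\eta)p_+)} .
\]
The exponent is negative for small $\eta$, because $zp_+>2$.

For \eqref{eq:offdiag}, we count pairs per block. There are $O(4^{-j})$ admissible pairs for each $j\ge0$. For $j<0$, only pairs whose two squares lie in different blocks appear in $O_\Lambda$. They are within distance $O(2^j\ell)$ of the boundary of a block, so there are $O(2^{|j|})$ of them. For the same reason there are $O(\ell)$ pairs of neighbours. The admissible pairs contribute, per block, at most
\[
C\big(\tau(\ell)/s\big)^{p_-}\Big[\sum_{j\ge0}2^{-j(2-(z+\eta)p_-)}+\sum_{j<0}2^{|j|(1-(z-2\eta)p_-)}\Big].
\]
Both series converge for small $\eta$, because $1<zp_-<2$.
\end{proof}

\subsection{Lower bound}

The error in \eqref{eq:offdiag} is of the same order as the contribution of one block, so a lower bound needs a separate argument. We keep only a sparse set of blocks.

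\begin{prop}\label{prop:lower}
There are $\delta,c>0$ such that, for all $\ell\ge4$ and all large $m$,
\[
\E\,n(\delta\tau(\ell);K_\Lambda)\ge c\,|\Lambda|\,\ell^{-2}.
\]
\end{prop}

\begin{proof}
Let $B=Q_{\ell/4}$ and $B'=B+\ell/2$. For $x\in B$ and $y\in B'$ we have $\operatorname{Re}\frac1{y-x}\ge\frac1{4\ell}$. Testing $K_{Q_\ell}$ against $\ind_Be^{-\gamma h/2}$ and $\ind_{B'}e^{\gamma h/2}$ gives $\|K_{Q_\ell}\|\ge cW(B,B')$. By \eqref{eq:W} and the tightness in Lemma \ref{lem:Z}, we can fix $\delta>0$ such that
\begin{equation}\label{eq:norm}
\PP\big(\|K_{Q_\ell}\|>3\delta\tau(\ell)\big)\ge\tfrac12\qquad\text{for all }\ell\ge4 .
\end{equation}

Let $P$ be a large power of two, and suppose $2^m\ge P$. From each dyadic square of side $P\ell$ select the lower left block. This gives $I=|\Lambda|/(P\ell)^2$ blocks $B_i$, with union $U$. For $i\ne j$, the product $B_i\times B_j$ is contained in a single admissible pair. Put $\eps:=p_0/16$ and write
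\[
\ind_UK_\Lambda\ind_U=\sum_iK_{B_iB_i}+O_1+O_2 .
\]
Here $O_1$ collects the terms $K_{B_iB_j}$ whose admissible pair has side less than $P^{1+\eps}\ell$, and $O_2$ collects the others.

The pairs in $O_1$ are at distance at least $P\ell/2$, and they have $J\le CP^{2\eps}$ possible displacements. So $O_1$ is a sum of $J$ orthogonal sums. By Lemma \ref{lem:pair}(i) and (iii),
\[
\E\,n(\delta\tau(\ell);O_1)\le C\,IJ\,(J/\delta)^{p_0}P^{-p_0/2}\le C_\delta\,I\,P^{-p_0/4}.
\]

The operator $O_2$ is a compression of the sum over all admissible pairs of side $2^j\ell\ge P^{1+\eps}\ell$. Give the threshold $2^{-j}\delta\tau(\ell)$ to the side $2^j\ell$, and apply Lemma \ref{lem:onescale} with a small exponent $p$. This yields
\[
\E\,n(\delta\tau(\ell);O_2)\le C_\delta\,\frac{|\Lambda|}{\ell^2}\sum_{2^j\ge P^{1+\eps}}2^{-j(2-(z+1)p)}\le C_\delta\,I\,P^{2-(1+\eps)(2-(z+1)p)} .
\]
We choose $p$ so small that the last exponent is negative.

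Now fix $P$ so large that both expectations are at most $I/8$. By \eqref{eq:norm}, stationarity and Ky Fan's inequality,
\[
\frac I2\le\E\,n\Big(3\delta\tau(\ell);\sum_iK_{B_iB_i}\Big)\le\E\,n(\delta\tau(\ell);K_\Lambda)+\frac I4 .\qedhere
\]
\end{proof}

\section{The density of states}\label{sec:dos}

\subsection{The infinite-volume limit}

The boundary condition in $H_\Lambda$ is non-local, so we must check that it does not affect the density of states. For a square $\Lambda=Q_b$, let $\cN_b$ be the expected counting measure of the eigenvalues of $H_\Lambda$, divided by $b^2$.

\begin{prop}\label{prop:thermo}
As $b\to\infty$, the measures $\cN_b$ converge vaguely to $\cN$.
\end{prop}

\begin{proof}
Proposition \ref{prop:upper}, with blocks of side $\ell\in[1,2)$, gives
\begin{equation}\label{eq:growth}
\cN_b([-E,E])\le C(1+E^4)\qquad\text{for all }b\ge1,\ E>0 .
\end{equation}
Let $F$ be a real Schwartz function whose Fourier transform is supported in $[-w,w]$. Let $Y$ be the set of points of $\Lambda$ within distance $w$ of $\partial\Lambda$. By \eqref{eq:finitespeed},
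\begin{equation}\label{eq:layer}
\int F^2\dd\cN_b=\frac{|\Lambda\setminus Y|}{b^2}\int F^2\dd\cN+\frac1{b^2}\,\E\|\ind_YF(H_\Lambda)\|_2^2 .
\end{equation}
Applying this to the dilates of a fixed $F$ shows that $\cN$ also satisfies \eqref{eq:growth}.

We claim that the last term in \eqref{eq:layer} tends to zero. Since $\ind_YF(H_\Lambda)=(\ind_YR_\Lambda)(H_\Lambda F(H_\Lambda))$, the bounds \eqref{eq:split} and \eqref{eq:growth} show that this term is at most
\[
C_F\big[b^{-2}\,\E\,n(s;\ind_YR_\Lambda)+s^2\big]\qquad\text{for every }s>0 .
\]
Moreover, $n(s;\ind_YR_\Lambda)=n(s;\ind_YK_\Lambda)+n(s;K_\Lambda\ind_Y)$. Fix $\ell_0\ge1$ and cut $\Lambda$ into blocks of side $\ell\in[\ell_0,2\ell_0)$. Only $O(b)$ blocks meet $Y$, and by \eqref{eq:whole} each has an expected count that is bounded in terms of $\ell_0$ and $s$. Using \eqref{eq:offdiag} for the rest, we get
\[
\limsup_{b\to\infty}b^{-2}\,\E\,n(s;\ind_YR_\Lambda)\le C\ell_0^{-2}\big[(\tau(\ell_0)/s)^{p_-}+\ell_0s^{-4}\big].
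\]
The right-hand side tends to zero as $\ell_0\to\infty$, because $zp_-<2$. Letting $s\to0$ proves the claim.

Thus $\int F^2\dd\cN_b\to\int F^2\dd\cN$. The functions $F$ considered are dense in the real Schwartz space. By \eqref{eq:growth}, the convergence extends to all real $F\in C_c^\infty(\R)$, and this implies vague convergence.
\end{proof}

In particular, for $0<s'<s<s''$,
\begin{equation}\label{eq:portmanteau}
\limsup_{b\to\infty}b^{-2}\,\E\,n(s'';K_{Q_b})\le N(1/s)\le\liminf_{b\to\infty}b^{-2}\,\E\,n(s';K_{Q_b}).
\end{equation}

\subsection{Proof of Theorem \ref{thm:dos}(i)}

Put $\nu_\ell(s):=\E\,n(s\tau(\ell);K_{Q_\ell})$. The next lemma reduces the density of states to a single box.

\begin{lem}\label{lem:sandwich}
Fix $s>0$ and $\delta\in(0,\frac12)$. As $\ell\to\infty$,
\[
\nu_\ell\big((1+2\delta)s\big)-C(\delta s)^{-p_-}-o(1)\le\ell^2N\Big(\frac1{s\tau(\ell)}\Big)\le\nu_\ell\big((1-2\delta)s\big)+C(\delta s)^{-p_-}+o(1),
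\]
where $C$ depends on neither $s$ nor $\delta$.
\end{lem}

\begin{proof}
Let $u=s\tau(\ell)$, and sum over the blocks $B$ of $\Lambda=Q_{2^m\ell}$. Ky Fan's inequality gives
\begin{align*}
n((1-\delta)u;K_\Lambda)&\le\sum_Bn((1-2\delta)u;K_{BB})+n(\delta u;O_\Lambda),\\
n((1+\delta)u;K_\Lambda)&\ge\sum_Bn((1+2\delta)u;K_{BB})-n(\delta u;O_\Lambda).
\end{align*}
Take expectations, divide by the number of blocks, and let $m\to\infty$. The claim follows from \eqref{eq:portmanteau}, \eqref{eq:offdiag} and $\ell\,\tau(\ell)^{-4}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dos}(i)]
By \eqref{eq:whole}, $\nu_\ell(1/2)$ is bounded. Lemma \ref{lem:sandwich} with $s=1$ and $\delta=1/4$ then gives $N(1/\tau(\ell))\le C\ell^{-2}$ for large $\ell$. Proposition \ref{prop:lower} and \eqref{eq:portmanteau} give $N(2/(\delta\tau(\ell)))\ge c\ell^{-2}$, with $\delta$ as in that proposition. To conclude, note that $\tau$ takes all large values and that
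\begin{equation}\label{eq:inverse}
L(s\tau(\ell))\sim s^{1/z}\ell\qquad\text{as $\ell\to\infty$, for each fixed $s>0$.}\qedhere
\end{equation}
\end{proof}

\section{The scaling limit and Weyl's law}\label{sec:limit}

Throughout this section we assume \eqref{eq:star}.

\subsection{Proof of Theorem \ref{thm:limit}}

Let $t=\log\ell$ and $\mu_t^\pm:=e^{\pm\gamma G}M_t^\pm$. Let $\cK^t$ and $\cR^t$ be defined like $\cK_D$ and $\cR_D$, with $\mu_t^\pm$ in place of $\mu^\pm$. The value $t=\infty$ refers to $\mu^\pm$ themselves.

By \eqref{eq:selfsim} and $\tau(\ell)=\ell a_t$, we can realise $h$ so that $\tau(\ell)^{-1}R_{\ell D}$ is unitarily equivalent to $\cR^t$. The unitary map rescales space and multiplies by the square roots of the densities of $\mu_t^\pm$. The constant $X_t(0)$ cancels in \eqref{eq:K}. Consequently, for $F\in C_c(\R)$ and $\chi\in C(\overline D)$,
\begin{equation}\label{eq:trace}
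\int F(E)\chi(x)\,\Xi_\ell(\dd E,\dd x)=\Tr\big[\chi\,\Phi(\cR^t)\big],\qquad\Phi(\lambda):=F(1/\lambda),\quad\Phi(0):=0 .
\end{equation}
The function $\Phi$ is continuous and vanishes near $0$. It suffices to show that finitely many traces of this form converge jointly in law to their values at $t=\infty$.

By Lemma \ref{lem:joint}, $(\mu_t^+,\mu_t^-)$ converges in law to $(\mu^+,\mu^-)$. A stationary random measure almost surely does not charge a given Lebesgue-null set. So the convergence also holds for the restrictions to $D$ and to dyadic squares.

\medskip\noindent\emph{Step 1: removing the diagonal.}
For an admissible pair $(B,B')$ of side $r\in2^{\Z}$, put
\[
W_t(B,B'):=\operatorname{dist}(B,B')^{-1}\big(\mu_t^-(B)\,\mu_t^+(B')\big)^{1/2}.
\]
Lemma \ref{lem:pair}(ii) and Fatou's lemma give, for $0<p<p_*$,
\begin{equation}\label{eq:Wt}
\E[W_t^p]\le C\big(\tau(r\ell)/\tau(\ell)\big)^p\quad(r\ell\ge1),\qquad\qquad\E[W_\infty^p]\le Cr^{zp}\quad(r>0).
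\end{equation}

Let $\cK^{t,\eta}$ be obtained by multiplying the kernel of $\cK^t$ by a continuous function of $|x-y|$ with values in $[0,1]$, equal to $0$ on $[0,\eta]$ and to $1$ on $[2\eta,\infty)$. A point $(x,y)$ with $|x-y|\le2\eta$ can only belong to an admissible pair of side at most $2\eta$. We bound the kernel by its modulus and use Lemma \ref{lem:pair}(i) and orthogonality. This gives
\begin{equation}\label{eq:trunc}
\sup_{\eta'\le\eta}\|\cK^t-\cK^{t,\eta'}\|\le C\sum_{1/\ell\le r\le2\eta}\ \max_{\text{side }r}W_t+\Delta_t ,
\end{equation}
where the maximum is over admissible pairs meeting $D\times D$. The term $\Delta_t$ accounts for the neighbours at the smallest scale. As in Lemma \ref{lem:onescale}, it satisfies $\E[\Delta_t^4]\le C\ell^2\tau(\ell)^{-4}\to0$. For $t=\infty$ this term is absent and the sum runs over all $r\le2\eta$.

There are $O(r^{-2})$ pairs of side $r\le1$. By \eqref{eq:Wt}, \eqref{eq:potter} and $zp_+>2$, we have $\E[\max W_t^{p_+}]\le Cr^c$ uniformly in $t\le\infty$. So the right-hand side of \eqref{eq:trunc} tends to zero in probability as $t\to\infty$ and then $\eta\to0$. For $t=\infty$ it tends to zero almost surely as $\eta\to0$. In particular, the integral in \eqref{eq:cK} converges absolutely for $\mu^-$-almost every $x$. Also $\cK_D$ is a norm limit of Hilbert--Schmidt operators, and hence compact.

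\medskip\noindent\emph{Step 2: continuous kernels.}
Fix $\eta$, and let $\cR^{t,\eta}$ be the block operator built from $\cK^{t,\eta}$. By Skorokhod's representation theorem we may suppose, in this step, that $\mu_t^\pm|_D\to\mu^\pm|_D$ weakly almost surely. For $j\ge2$, the trace $\Tr[\chi(\cR^{t,\eta})^j]$ is a sum of integrals of bounded continuous functions against products of these measures, so it converges. In particular $\|\cR^{t,\eta}\|_2$ stays bounded. Approximate $\Phi(\lambda)/\lambda^2$ uniformly by polynomials on a compact interval containing the spectra. This shows that
\[
\Tr\big[\chi\Phi(\cR^{t,\eta})\big]\xrightarrow[t\to\infty]{}\Tr\big[\chi\Phi(\cR^{\infty,\eta})\big].
\]

\medskip\noindent\emph{Step 3: conclusion.}
Suppose that $\Phi$ vanishes on $[-4s,4s]$. Choose $\eta_0$ so that, with probability close to one and for all large $t\le\infty$, the left-hand side of \eqref{eq:trunc} at $\eta=\eta_0$ is at most $s$. On this event, for all $\eta\le\eta_0$, the ranks of $\Phi(\cR^t)$ and $\Phi(\cR^{t,\eta})$ are at most
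\[
n(s;\cR^{t,\eta_0})\le s^{-2}\|\cR^{t,\eta_0}\|_2^2 ,
\]
which is tight. The map $\cR\mapsto\Phi(\cR)$ is uniformly continuous in norm on bounded sets of self-adjoint operators. By Step 1, the difference between $\Tr[\chi\Phi(\cR^t)]$ and $\Tr[\chi\Phi(\cR^{t,\eta})]$ therefore tends to zero in probability as $t\to\infty$ and then $\eta\to0$. The same holds at $t=\infty$. Together with Step 2, this proves the joint convergence of the traces \eqref{eq:trace}. \qed

\subsection{Proof of Theorem \ref{thm:dos}(ii)}

Let $\nu(s):=\E\,n(s;\cK_Q)$. We first claim that, for each $s>0$, the variables $n(s\tau(\ell);K_{Q_\ell})$ are uniformly integrable as $\ell\to\infty$. By Ky Fan's inequality, they are at most
\[
n\big(\tfrac s2\tau(\ell);K_{Q_\ell}-K^{(k)}\big)+n\big(\tfrac s2\tau(\ell);K^{(k)}\big).
\]
The first term involves a number of admissible pairs that depends only on $k$. It is bounded in $L^2(\PP)$ for fixed $k$, by Lemma \ref{lem:pair}(i) and (ii) with a small exponent. By \eqref{eq:whole}, the second term has expectation at most $C_s2^{-ck}+o(1)$. This proves the claim. With Theorem \ref{thm:limit}, it shows that $\nu$ is finite and that $\nu_\ell(s)\to\nu(s)$ at every continuity point of $\nu$.

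Let $\underline c$ and $\overline c$ be the lower and upper limits of $N(E)L(1/E)^2$ as $E\to0$. Both lie in $(0,\infty)$ by part (i). Lemma \ref{lem:sandwich}, \eqref{eq:inverse} and the monotonicity of $\nu$ give, for every $s>0$ and $\delta\in(0,\frac13)$,
\[
s^{2/z}\Big[\nu\big((1+3\delta)s\big)-C(\delta s)^{-p_-}\Big]\le\underline c\le\overline c\le s^{2/z}\Big[\nu\big((1-3\delta)s\big)+C(\delta s)^{-p_-}\Big].
\]
Since $p_-<2/z$, the error terms vanish as $s\to0$. Letting $s\to0$ and then $\delta\to0$, we obtain
\[
\limsup_{s\to0}s^{2/z}\nu(s)\le\underline c\le\overline c\le\liminf_{s\to0}s^{2/z}\nu(s).
\]
So all four quantities are equal, and
\begin{equation}\label{eq:constant}
\mathfrak c:=\lim_{E\to0}N(E)L(1/E)^2=\lim_{s\to0}s^{2/z}\nu(s)\in(0,\infty).
\end{equation}
This completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:weyl}}

We use three properties of the limiting operator.

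\medskip\noindent\emph{Scaling.} Apply Theorem \ref{thm:limit} to $H_{\ell rD}$ in two ways, with the domains $rD$ and $D$. Since $\tau(r\ell)/\tau(\ell)\to r^z$, the singular values of $\cK_{rD}$ have the same law as those of $r^z\cK_D$.

\medskip\noindent\emph{Ergodicity.} Multiplying $\mu^+$ by a constant and dividing $\mu^-$ by the same constant does not change singular values. So $n(s;\cK_{j+Q})$, for $j\in\Z^2$, is a fixed function of the restriction of $(\nabla G,M^+,M^-)$ to $j+Q$. The field $\nabla G$ is stationary and Gaussian, with covariance tending to zero. It is independent of $(M^+,M^-)$, which has finite range of dependence. Hence these counts form a stationary mixing field, with mean $\nu(s)$.

\medskip\noindent\emph{Additivity.} The proof of \eqref{eq:offdiag} applies to $\mu^\pm$ with $\ell=1$, using the second bound in \eqref{eq:Wt} and admissible pairs of all sides. There is now no term from neighbours. By compression, for any union $U$ of unit lattice squares $B$ contained in a square of side $b\ge1$,
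\begin{equation}\label{eq:contadd}
\E\,n\Big(s;\cK_U-\bigoplus_{B\subset U}\cK_B\Big)\le Cb^2s^{-p_-}.
\end{equation}

\medskip
Let $U_r^-$ be the union of the unit lattice squares contained in $rD$, and $U_r^+$ the union of those meeting $rD$. Then $n(s;\cK_{rD})$ lies between $n(s;\cK_{U_r^-})$ and $n(s;\cK_{U_r^+})$. As $\partial D$ has zero area, $|U_r^\pm|/r^2\to|D|$ and the mean ergodic theorem applies along $U_r^\pm$. With Ky Fan's inequality and \eqref{eq:contadd}, we get for $\delta\in(0,1)$
\[
\limsup_{r\to\infty}\E\Big|r^{-2}n(s;\cK_{rD})-|D|\nu(s)\Big|\le|D|\Big[\nu\big((1-\delta)s\big)-\nu\big((1+\delta)s\big)\Big]+C(\delta s)^{-p_-}.
\]
Take $r^z=sE$. By scaling, $s^{2/z}r^{-2}n(s;\cK_{rD})$ has the law of $E^{-2/z}n(1/E;\cK_D)$. Multiply the last display by $s^{2/z}$, let $s\to0$ and then $\delta\to0$, and use \eqref{eq:constant}. This shows that $E^{-2/z}n(1/E;\cK_D)\to\mathfrak c|D|$ in $L^1(\PP)$. Since $n(1/E;\cK_D)=\#\{n:0<E_n<E\}$, the theorem follows. \qed

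\section{Dynamical delocalisation}\label{sec:transport}

\subsection{Overview of strategy}

Suppose that wave packets stayed within distance $\eta L(T)$ of their starting point up to time $T$, with $\eta$ small. Then the states with energy $O(1/T)$ could be confined to boxes of that size. By Theorem \ref{thm:dos}, each box would have to hold about $\eta^2$ of them on average. But \eqref{eq:whole} shows that such a box holds only about $\eta^{zp_+}$, which is much smaller.

\subsection{Proof of Theorem \ref{thm:transport}}

Let $F(E)=\int_{-1}^1\widehat F(t)e^{itE}\dd t$, where $\widehat F$ is smooth, even and non-negative, is supported in $[-1,1]$ and has integral one. Then $F$ is a Schwartz function, $|F|\le1$, and $F\ge\frac12$ on $[-1,1]$. For an integer $\ell\le T$, to be chosen below, put
\[
\Psi:=F(TH)\varphi(H)\ind_{Q_\ell}.
\]
For large $T$ we have
\begin{equation}\label{eq:mass}
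\E\|\Psi\|_2^2\ge\tfrac12\,\ell^2N(1/T),\qquad\E\|H\Psi\|_2^2\le C\,T^{-2}\ell^2N(1/T).
\end{equation}
The first bound follows from $F\ge\frac12$ on $[-1,1]$. For the second, note that Theorem \ref{thm:dos}(i) and $2/z<2$ give $N(\lambda/T)\le C\lambda^2N(1/T)$ when $\lambda\ge1$ and $\lambda/T$ is bounded. We then sum over dyadic $\lambda$, using the rapid decay of $F$.

Let $B$ and $\Lambda$ be the squares concentric with $Q_\ell$ of sides $3\ell$ and $5\ell$. The operator $F(TH)$ is an average of $e^{itH}$ over $|t|\le T$. Cutting $Q_\ell$ into unit squares and using stationarity, we find
\begin{equation}\label{eq:tail}
\E\|\ind_{B^c}\Psi\|_2^2\le\ell^{2-q}\mathcal M_q(T).
\end{equation}

Choose $\chi\in C_c^\infty(\Lambda)$ with $0\le\chi\le1$, $\chi=1$ on $B$, and $|\nabla\chi|\le C/\ell$. The range of $\Psi$ lies in the domain of $H$, which is contained in $H^1_{\mathrm{loc}}$. So \eqref{eq:leftinverse} gives
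\[
\chi\Psi=R_\Lambda\big(\chi H\Psi+[H,\chi]\Psi\big).
\]
The commutator $[H,\chi]$ is multiplication by a matrix of norm at most $C/\ell$ that vanishes on $B$. Applying \eqref{eq:split} with $s=\delta T$, we obtain
\[
\|\Psi\|_2^2\le\|\chi\Psi\|_2^2+\|\ind_{B^c}\Psi\|_2^2\le C\,n(\delta T;K_\Lambda)+2\delta^2T^2\|H\Psi\|_2^2+CT^2\ell^{-2}\|\ind_{B^c}\Psi\|_2^2
\]
for $\delta\in(0,1)$. Take expectations and use \eqref{eq:mass}, \eqref{eq:tail} and \eqref{eq:whole}. Fix $\delta$ so small that the middle term on the right is absorbed by the left-hand side. This leaves
\begin{equation}\label{eq:final}
\tfrac14\,\ell^2N(1/T)\le C\big(\tau(\ell)/T\big)^{p_+}+C\ell^2T^{-4}+CT^2\ell^{-q}\mathcal M_q(T).
\end{equation}

Now let $\ell=\lfloor\eta L(T)\rfloor$, which is at most $T$ for large $T$ because $z>1$. By Theorem \ref{thm:dos}(i), the left-hand side of \eqref{eq:final} is at least $c\eta^2$ for large $T$. The first term on the right converges to $C\eta^{zp_+}$, and the second tends to zero. Since $zp_+>2$, we can fix $\eta$ with $C\eta^{zp_+}<c\eta^2/2$. Then $T^2\ell^{-q}\mathcal M_q(T)$ is bounded away from zero for large $T$, which is the claim. \qed

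\end{document}
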